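\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\uuu}{\mathcal{U}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\mf}{\mathrm{mf}}
\newcommand{\lra}{\longrightarrow}

\title{Isomorphic modular blocks with inequivalent lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

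\begin{document}
\maketitle

\begin{abstract}
For every odd prime $p$ we construct finite groups with a single $p$-block
whose group algebras over $\FF_{p^2}$ are isomorphic, but are not Morita
equivalent over any complete discrete valuation ring $\OO$ of mixed
characteristic $(0,p)$. These blocks have isomorphic defect groups and
non-isomorphic fusion systems. We also construct blocks whose Morita-Frobenius
number is one over the residue field and arbitrarily large over $\OO$. The
isomorphisms come from automorphisms of the algebra of the defect group, which is the
Grothendieck construction of a prestack. In characteristic $p$, the twist of
this prestack cancels an obstruction, in a way described to first order by the first higher component of the
Gerstenhaber-Schack differential of Dinh Van and Lowen.
\end{abstract}

\section{Introduction}

In this introduction, $p$ is a prime and $\OO$ is a complete discrete valuation
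ring of characteristic zero whose residue field $k$ is algebraically closed of
characteristic $p$. Morita equivalences are always linear over the ground ring.
For a finite group $G$, the blocks of $kG$ are the reductions of the blocks of
$\OO G$, and a Morita equivalence between blocks over $\OO$ reduces to one over
$k$. It is a basic problem in block theory to decide what is lost in this
reduction. For instance, it is the reason why Donovan's conjecture is studied in
two versions. We refer to \cite{EEL}, \cite{Lin}, \cite{NS} for background, and
consider the problem in three forms:
\begin{enumerate}
\item[(Q1)] If two blocks are Morita equivalent over $k$, are they Morita
equivalent over $\OO$?
\item[(Q2)] If two blocks with isomorphic defect groups are Morita equivalent
over $k$, are their fusion systems isomorphic?
\item[(Q3)] Do the Morita-Frobenius numbers of a block over $k$ and over $\OO$
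coincide?
\end{enumerate}
To explain (Q3), let $b^{(m)}$ be the block idempotent obtained from a block
idempotent $b\in kG$ by raising its coefficients to the power $p^m$. The number
$\mf_k(b)$ is the least $m\ge1$ for which $kGb$ and $kGb^{(m)}$ are Morita
equivalent. The number $\mf_{\OO}(b)$ is defined in the same way using the
corresponding blocks of $\OO G$. These numbers measure the rationality of a
block, which is one of the two halves of Donovan's conjecture \cite{Kes},
\cite{EEL}.

Over $\OO$ there are strong rigidity theorems. A $p$-group is determined by its
$p$-adic group ring \cite{RS}, \cite{Wei}, and this extends to groups with a
normal $p$-subgroup containing its centralizer (see \cite{HK}). Over either
ring, a Morita equivalence with endopermutation source preserves defect groups
and fusion systems \cite{Pui}. The closest earlier result in the negative
direction concerns the prime $2$. In \cite{GMR}, Garc\'ia-Lucas, Margolis and
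del R\'io find non-isomorphic $2$-groups with isomorphic modular group algebras,
which answers (Q1) negatively for $p=2$. No such pair of $p$-groups is known for
odd $p$ (see \cite{Tuz} for recent work), and to our knowledge (Q1) and (Q2) have
remained open for every odd prime. As for (Q3), Benson and Kessar give the first
blocks with $\mf_k>1$ in \cite{BK}. Livesey shows that $\mf_{\OO}$ is unbounded
\cite{Liv}, and Eisele and Livesey show that $\mf_k$ is unbounded \cite{EL}. We
know of no earlier block for which the two numbers differ.

The goal of this paper is to answer all three questions negatively for every odd
prime. For (Q1) and (Q2), we prove the following (Theorem \ref{thmA}):

\begin{theorem}\label{introA}
Let $p$ be odd and $m\geq1$. There are solvable groups $G_0,\dots,G_m$ of order
$8^mp^{8m+1}$, each with a single $p$-block, such that
\begin{enumerate}
\item the algebras $\FF_{p^2}G_j$ are all isomorphic;
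\item the algebras $\OO G_j$ are pairwise not Morita equivalent;
\item the $G_j$ have isomorphic normal Sylow $p$-subgroups, and pairwise
non-isomorphic fusion systems.
\end{enumerate}
\end{theorem}

Thus a single Morita equivalence class over $k$ can contain arbitrarily many
classes over $\OO$. Our second result (Theorem \ref{thmB}) answers (Q3). It also
shows that (Q1) still fails if the fusion systems are required to agree.

\begin{theorem}\label{introB}
Let $p$ and $\ell$ be distinct odd primes. There is a solvable group with exactly
$\ell$ blocks in characteristic $p$, all with the same defect group and fusion
system, such that the $\ell-1$ non-principal blocks are isomorphic over $k$ and
pairwise not Morita equivalent over $\OO$. Each non-principal block $b$ satisfies
\[
\mf_k(b)=1,\qquad \mf_{\OO}(b)=\text{the order of $p$ in }\FF_\ell^{\times}.
\]
In particular, $\mf_{\OO}$ is not bounded by any function of $\mf_k$ and $p$.
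\end{theorem}

We phrase our construction in the language of Dinh Van and Lowen \cite{DL}. They show that the
Hochschild theory of the Grothendieck construction of a prestack is governed by
a Gerstenhaber-Schack complex whose differential
\begin{equation}\label{introd}
d=d_0+d_1+d_2+\cdots
\end{equation}
has, besides its Hochschild part $d_0$ and simplicial part $d_1$, higher
components built from the twists. In particular, a cochain which is not closed
under $d_1$ may be completed to a cocycle by means of $d_2$. A similar cancellation occurs for our
automorphisms of a group algebra. For a suitable Heisenberg group $P$ with
generators of order $p^2$, the algebra $kP$ is the Grothendieck construction of a
prestack on $\ZZ/p$. The substitution
\begin{equation}\label{introsub}
Y\longmapsto Y\big(1+\lambda(X-1)\big),\qquad\lambda\in k,
\end{equation}
on a non-commuting pair of generators has a non-zero simplicial obstruction. In
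characteristic $p$, this obstruction is cancelled by an automorphism of the fibre
acting on the twist.

The Frattini quotient $V$ of $P$ is a symplectic space over $\FF_p$, and the
substitutions \eqref{introsub} realize the whole group $\Sp(k\otimes V)$ by
automorphisms of $kP$. Over $\OO$, only symmetries defined over $\FF_p$ remain.
For the groups $P\rtimes E$ that we consider, where $E$ is a $p'$-group acting
symplectically on $V$, the situation is summarized by the diagram
\[
\xymatrix{
{\text{Morita equivalence over }\OO}\ar@{=>}[r]\ar@{=>}[d]_{\S\ref{parrigid}}
&{\text{Morita equivalence over }k}\\
{\text{similitude over }\FF_p}&{\text{isometry over }k}\ar@{=>}[u]_{\S\ref{parflex}}
}
\]
in which the bottom row refers to equivariant maps between the symplectic spaces,
on the left up to a change of the acting group by an automorphism. The two
conditions in the bottom row differ by discriminants of quadratic forms, and this
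gives the examples.

We proceed as follows. In \S\ref{parpre} we recall prestacks on groups and the
relevant part of \eqref{introd}. The automorphisms \eqref{introsub} are
constructed in \S\ref{parflex}, where we deduce the comparison over $k$ (Theorem
\ref{thmflex}). Rigidity over $\OO$ is proved in \S\ref{parrigid} (Theorem
\ref{thmrigid}), and the examples are given in \S\ref{parex}. The only
substantial result that we use without proof is Weiss' theorem on permutation
lattices.

Some of the ingredients are well known in other settings. Substitutions of the
shape \eqref{introsub} occur as mutations of quantum tori \cite{FG}. The use of
Weiss' theorem to control Morita equivalences over $\OO$ follows \cite{BKL} and
\cite{Liv}, and Lemma \ref{coleman} is Coleman's argument \cite{Col}. Since our
groups have isomorphic Sylow subgroups, we do not decide the modular isomorphism
problem for $p$-groups of odd order.

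\section{Prestacks on groups}\label{parpre}

Let $k$ be a field. In this section we specialize the notions of \cite{DL} to the
case where the base category is a group and the fibre is an algebra. After
identifying the role of $d_2$ in \S\ref{pard2}, we give the corresponding
non-linear statement for a cyclic base in \S\ref{parcyc}.

\subsection{The Grothendieck construction}

\begin{definition}
A \emph{prestack} $\aaa=(S,f,c)$ on a group $\Gamma$ consists of a $k$-algebra
$S$, automorphisms $f^x$ of $S$, and \emph{twists} $c^{x,y}\in S^\times$, for
$x,y\in\Gamma$. We require $f^1=1$, $c^{1,x}=c^{x,1}=1$ and
\[
c^{x,y}f^yf^x(s)=f^{xy}(s)\,c^{x,y},\qquad
c^{x,yz}c^{y,z}=c^{xy,z}f^z(c^{x,y}).
\]
It is a \emph{presheaf} if all twists equal $1$. Its \emph{Grothendieck
construction} is the crossed product $\tilde{\aaa}=\bigoplus_{x\in\Gamma}[x]S$,
with multiplication
\[
[x]s\cdot[y]s'=[xy]\,c^{x,y}f^y(s)s'.
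\]
\end{definition}

\begin{definition}
An \emph{isomorphism} $(g,\tau):(S,f,c)\lra(S',f',c')$ consists of an algebra
isomorphism $g:S\lra S'$ and units $\tau^x\in S'$, with $\tau^1=1$, such that
\begin{align}
\tau^x\,g(f^x(s))&=f'^x(g(s))\,\tau^x,\label{mor1}\\
\tau^{xy}\,g(c^{x,y})&=c'^{x,y}f'^y(\tau^x)\,\tau^y.\label{mor2}
\end{align}
\end{definition}

Our $\tau$ is the inverse of the one in \cite{DL}. Equations \eqref{mor1} and
\eqref{mor2} say exactly that
\begin{equation}\label{induced}
[x]s\longmapsto[x]\,\tau^xg(s)
\end{equation}
is multiplicative. So an isomorphism of prestacks induces an isomorphism of
Grothendieck constructions.

\subsection{The component $d_2$}\label{pard2}

A cochain of degree one in the complex $\CC^\bullet_{\mathrm{GS}}(\aaa)$ of
\cite{DL} is a pair $(g_1,\tau_1)$, where $g_1$ is a linear endomorphism of $S$
and $\tau_1$ is a family of elements $\tau_1^x\in S$. Up to the sign of $\tau_1$,
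the normalized reduced cocycles are the pairs for which
$(1+\epsilon g_1,1+\epsilon\tau_1)$ is an automorphism of $\aaa$ over the dual
numbers. For such a pair $g_1$ is a derivation, and \eqref{mor2} becomes
\begin{equation}\label{d2}
c^{x,y}\big(f^y(\tau_1^x)+\tau_1^y\big)-\tau_1^{xy}c^{x,y}=g_1(c^{x,y}).
\end{equation}
Up to signs, the left hand side is $d_1\tau_1$ and the right hand side is
$d_2g_1$. For a presheaf the right hand side is zero, and $\tau_1$ has to be a
simplicial cocycle. For a prestack it is enough to find a suitable derivation
with prescribed values on the twists.

\subsection{Cyclic groups}\label{parcyc}

Let $\sigma$ be an automorphism of $S$ with $\sigma^p=1$, and let $t$ be a central
unit of $S$ fixed by $\sigma$. We define a prestack $\aaa(S,\sigma,t)$ on
$\ZZ/p=\{0,\dots,p-1\}$ by
\[
f^i=\sigma^i,\qquad
c^{i,j}=\begin{cases}1&\text{if }i+j<p,\\ t&\text{if }i+j\ge p.\end{cases}
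\]
With $Y=[1]$, its Grothendieck construction is $\bigoplus_{i=0}^{p-1}Y^iS$, where
$sY=Y\sigma(s)$ and $Y^p=t$. For a central unit $u$ of $S$, put
\[
N(u)=u\,\sigma(u)\cdots\sigma^{p-1}(u).
\]

\begin{lemma}\label{cyclic}
Let $u$ be a central unit of $S$, and let $g$ be an automorphism of $S$ which
commutes with $\sigma$ and satisfies
\begin{equation}\label{normeq}
g(t)=N(u)\,t.
\end{equation}
Then $g$ extends to an automorphism of $\bigoplus_iY^iS$ with $Y\mapsto Yu$.
\end{lemma}

\begin{proof}
Put $\tau^i=u\,\sigma(u)\cdots\sigma^{i-1}(u)$ for $0\le i<p$. These units are
central and $g$ commutes with $\sigma$, so \eqref{mor1} holds. The product
$\sigma^j(\tau^i)\tau^j$ equals $\tau^{i+j}$ if $i+j<p$, and equals
$\tau^{i+j-p}N(u)$ otherwise. Hence \eqref{mor2} follows from \eqref{normeq}, and
we apply \eqref{induced}.
\end{proof}

\section{Comparison in characteristic $p$}\label{parflex}

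From now on, $p$ is odd. In this section $k$ is an arbitrary field of
characteristic $p$. We introduce our groups in \S\ref{pargroups}. In
\S\ref{partrans} we solve \eqref{normeq} and obtain automorphisms of their group
algebras, which we use in \S\ref{parcomp} to compare different semidirect
products.

\subsection{The groups}\label{pargroups}

A \emph{symplectic module} is a non-zero free $\ZZ/p^2$-module $W$ of finite rank
with a perfect alternating form. We put $V=W/pW$, and we write
$\langle-,-\rangle$ for the induced $\FF_p$-valued form, both on $W$ and on $V$.
The module $W$ has a symplectic basis $e_1,f_1,\dots,e_n,f_n$, and $e_1$ can be
chosen to lift any given non-zero vector of $V$. In particular, symplectic modules
of the same rank are isometric.

Let $P=P(W)$ be the set $W\times\FF_p$ with the group law
\[
(v,s)(w,s')=\big(v+w,\ s+s'+\tfrac12\langle v,w\rangle\big).
\]
This is a group of order $p^{4n+1}$. Its commutator subgroup is generated by the
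central element $Z=(0,1)$, and the commutator of $(v,s)$ and $(w,s')$ is
$Z^{\langle v,w\rangle}$. Its centre and its Frattini subgroup both equal
$pW\times\FF_p$. So the Frattini quotient is $V$, and an isomorphism
$P(W_1)\lra P(W_2)$ induces a \emph{similitude} $V_1\lra V_2$, that is, a linear
isomorphism which preserves the forms up to a scalar. If $J$ is the radical of
$kP$, the map $x\mapsto x-1$ gives the usual identification
\begin{equation}\label{cotangent}
k\otimes V\cong J/J^2.
\end{equation}

Let $E$ be a finite group of order prime to $p$. A \emph{symplectic $E$-module} is
a symplectic module $W$ on which $E$ acts by isometries. Then $E$ acts on $P(W)$
by $e(v,s)=(ev,s)$, and we put
\[
G(W)=P(W)\rtimes E.
\]

\subsection{Transvections}\label{partrans}

For $v\in V$ and $\lambda\in k$, let $T_{v,\lambda}$ be the transvection
$w\mapsto w+\lambda\langle v,w\rangle v$ of $k\otimes V$.

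\begin{proposition}\label{transvection}
Under \eqref{cotangent}, every $T_{v,\lambda}$ is induced by an automorphism of
the algebra $kP$.
\end{proposition}

\begin{proof}
We may assume that $v\neq0$. Choose a symplectic basis of $W$ in which $e_1$ lifts
$v$, and put
\[
X=(e_1,0),\qquad Y=(f_1,0),\qquad t=Y^p.
\]
The element $t$ is central of order $p$. The centralizer $C$ of $X$ has index $p$
in $P$, and
\[
C=C_0\times\langle t\rangle,
\]
where $C_0$ consists of the pairs $(w,s)$ with $w$ in the span of the basis
vectors other than $f_1$. Let $\sigma$ be the automorphism $s\mapsto Y^{-1}sY$ of
$S=kC$. It has order $p$, preserves $kC_0$, fixes $t$ and $Z$, and sends $X$ to
$XZ$. Thus $kP$ is the Grothendieck construction of $\aaa(S,\sigma,t)$.

Consider the central unit $u=1+\lambda(X-1)$ of $S$. Its norm $N(u)$ lies in
$kC_0$, is central in $S$, and is fixed by $\sigma$. The element
$u^p=1+\lambda^p(X^p-1)$ is also fixed by $\sigma$, because $X^p$ is central in
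$P$. Therefore
\begin{equation}\label{normp}
N(u)^p=\prod_{i=0}^{p-1}\sigma^i(u^p)=u^{p^2}=1+\lambda^{p^2}(X^{p^2}-1)=1.
\end{equation}
Since $S=kC_0\otimes k[t]/(t^p-1)$, it follows that there is an algebra
endomorphism $g$ of $S$ which is the identity on $kC_0$ and sends $t$ to $N(u)t$.
It is invertible, with inverse given by $t\mapsto N(u)^{-1}t$. It commutes with
$\sigma$, as we see on $kC_0$ and on $t$.

By Lemma \ref{cyclic}, there is an automorphism of $kP$ which fixes $C_0$ and
sends $Y$ to $Yu$. Since
\[
Yu-1\equiv(Y-1)+\lambda(X-1)\pmod{J^2},
\]
it induces $T_{v,\lambda}$.
\end{proof}

\begin{remark}
To first order in $\lambda$, equation \eqref{normeq} is the instance
\[
t\,X\,(1+Z+\dots+Z^{p-1})=g_1(t)
\]
of \eqref{d2}. The left hand side is not zero, so the component $d_2$ is really
needed. For the extraspecial group of exponent $p$ we would have a presheaf, with
$t=1$, and this equation would have no solution. It has no solution over a domain
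of characteristic zero either, since there every derivation of $S$ kills the
central element $t$ of finite order.
\end{remark}

\begin{proposition}\label{symplectic}
The image of $\Aut(kP)\lra\mathrm{GL}(J/J^2)$ contains $\Sp(k\otimes V)$.
\end{proposition}

\begin{proof}
Fix a symplectic basis of $V$. By Proposition \ref{transvection}, the image
contains the $T_{v,\lambda}$ for all basis vectors $v$. If $v$ and $v'$ are
distinct orthogonal basis vectors, it also contains
\[
T_{v+v',\lambda}\,T_{v,-\lambda}\,T_{v',-\lambda}:\quad
w\longmapsto w+\lambda\big(\langle v,w\rangle v'+\langle v',w\rangle v\big).
\]
These are all the long and short root elements of $\Sp(k\otimes V)$, and they
generate this group.
\end{proof}

\subsection{Semidirect products}\label{parcomp}

\begin{theorem}\label{thmflex}
Let $W_1$ and $W_2$ be symplectic $E$-modules. Suppose that there is an
$E$-equivariant isometry $k\otimes V_1\lra k\otimes V_2$. Then there is an algebra
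isomorphism
\[
kG(W_1)\lra kG(W_2)
\]
which is the identity on $E$.
\end{theorem}

\begin{proof}
Choose an isometry $W_1\cong W_2$, not necessarily equivariant, and use it to
identify $P(W_1)$ and $P(W_2)$ with one group $P$. We obtain two homomorphisms
$\rho_1,\rho_2:E\lra\Aut(kP)$. By assumption, their actions on $J/J^2$ are
conjugate under $\Sp(k\otimes V)$. By Proposition \ref{symplectic}, after
conjugating $\rho_1$ in $\Aut(kP)$ we may assume that these actions are equal.

For $i\ge1$, let $\uuu_i$ be the normal subgroup of $\Aut(kP)$ consisting of the
$\varphi$ with $(\varphi-1)(J)\subseteq J^{i+1}$. The map $\varphi\mapsto\varphi-1$
embeds $\uuu_i/\uuu_{i+1}$ into the additive group
$\Hom_k(J/J^2,J^{i+1}/J^{i+2})$. So $\uuu_i/\uuu_{i+1}$ is an $\FF_p$-vector space.
Moreover $\uuu_i=1$ for large $i$.

We have arranged that $\rho_1\equiv\rho_2$ modulo $\uuu_1$. Suppose that
$\rho_1\equiv\rho_2$ modulo $\uuu_i$. Then $e\mapsto\rho_1(e)\rho_2(e)^{-1}$ is a
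$1$-cocycle with values in $\uuu_i/\uuu_{i+1}$, on which $E$ acts by conjugation
through $\rho_2$. It is a coboundary, since $p$ does not divide $|E|$. So after
conjugating $\rho_1$ by an element of $\uuu_i$, we have $\rho_1\equiv\rho_2$ modulo
$\uuu_{i+1}$. After finitely many steps we find $\psi\in\Aut(kP)$ with
$\psi\rho_1(e)=\rho_2(e)\psi$ for all $e$, where $\rho_1$ is the original action.

The algebra $kG(W_i)$ is the Grothendieck construction of the presheaf on $E$ with
fibre $kP$ and $f^e=\rho_i(e)^{-1}$. The pair $(\psi,1)$ is an isomorphism between
these two presheaves, and \eqref{induced} gives the result.
\end{proof}

\section{Rigidity in characteristic zero}\label{parrigid}

Let $\OO$ be a complete discrete valuation ring of characteristic zero, with
maximal ideal $\mm$ and arbitrary residue field $k$ of characteristic $p$. In this
section we show that a Morita equivalence over $\OO$ between blocks of the groups
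$G(W)$ gives rise to a similitude over $\FF_p$. The blocks are described in
\S\ref{parblocks}, and the theorem is proved in \S\ref{parmorita}.

\subsection{The blocks}\label{parblocks}

We fix a $p'$-group $E$, a central subgroup $A\subseteq E$ and a central involution
$\iota\in E$. We put $\bar E=E/A$, and we choose a lift $\hat e\in E$ of each
$e\in\bar E$, with $\hat1=1$.

\begin{definition}
A symplectic $E$-module $W$ is \emph{admissible} if $\iota$ acts on $W$ as $-1$,
the group $A$ acts trivially on $W$, and $\bar E$ acts faithfully on $V$.
\end{definition}

Let $W$ be admissible, and put $P=P(W)$ and $G=G(W)$. Then $A$ is central in $G$.
The commutators $[x,\iota]$ with $x\in P$ include all elements $(v,0)$, so
\begin{equation}\label{iota}
[P,\iota]=P.
\end{equation}
For a character $\chi:A\lra\OO^\times$ with associated idempotent
$\varepsilon_\chi\in\OO A$, we put
\[
B=B(W,\chi)=\OO G\varepsilon_\chi .
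\]
We use the same notation for an element of $G$ and for its image in $B$. The
elements $x\hat e$, with $x\in P$ and $e\in\bar E$, form an $\OO$-basis of $B$. Let
$I(P)$ be the augmentation ideal of $\OO P$. The projection
\[
\pi:B\lra kE\varepsilon_\chi=\bigoplus_{e\in\bar E}k\hat e
\]
has kernel $\mm B+I(P)B$, which is contained in the radical of $B$. We write
$\gamma_e$ for the automorphism $x\mapsto\hat ex\hat e^{-1}$ of $P$. The cosets
$\Inn(P)\gamma_e$ are pairwise distinct, because $\bar E$ acts faithfully on $V$.

\begin{lemma}\label{coleman}
Let $\varphi\in\Aut(P)$, and let $\xi\in B$ satisfy $\xi x=\varphi(x)\xi$ for all
$x\in P$. If $\pi(\xi)\ne0$, then there is a unique $e\in\bar E$ with
$\varphi\in\Inn(P)\gamma_e$, and $\pi(\xi)\in k^\times\hat e$.
\end{lemma}

\begin{proof}
Let $P$ act on each set $P\hat e$ by $x\cdot h=\varphi(x)hx^{-1}$. The coefficients
of $\xi$ are constant on the orbits. The coefficient of $\hat e$ in $\pi(\xi)$ is
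the sum modulo $\mm$ of the coefficients of $\xi$ on $P\hat e$, and orbits with
more than one element contribute zero to it. If this coefficient is non-zero,
there is thus a fixed point $h\in P\hat e$. Then $\varphi$ is conjugation by $h$,
so $\varphi\in\Inn(P)\gamma_e$. This happens for at most one $e$.
\end{proof}

Taking $\varphi=1$, we see that $\pi$ maps the centralizer $B^P$ of $P$ into
$k\cdot1$. Hence $B^P$ has no idempotents other than $0$ and $1$, and $B$ is a
block. Its defect group is the normal Sylow subgroup $P$. Since
$C_G(P)=Z(P)\times A$ and $\varepsilon_\chi$ is $G$-stable, its fusion system is
the fusion system of $G$ on $P$.

\subsection{Morita equivalences}\label{parmorita}

The following theorem is due to Weiss \cite{Wei} for $\OO=\ZZ_p$. For general $\OO$
it is proved in \cite{MSZ}.

\begin{theorem}\label{weiss}
Let $L$ be a finite $p$-group, $N$ a normal subgroup of $L$, and $M$ an
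$\OO L$-module which is free of finite rank over $\OO$. If $M$ is free over
$\OO N$ and $M^N$ is a permutation $\OO[L/N]$-module, then $M$ is a permutation
$\OO L$-module.
\end{theorem}

If $e,e'\in\bar E$ commute, the commutator of their lifts lies in $A$ and does not
depend on the lifts. We denote it by $\{e,e'\}$.

\begin{theorem}\label{thmrigid}
Let $W_1$ and $W_2$ be admissible of the same rank, and let $\chi_1$ and $\chi_2$
be characters of $A$. Suppose that $B(W_1,\chi_1)$ and $B(W_2,\chi_2)$ are Morita
equivalent over $\OO$. Then there are a similitude $\bar\theta:V_1\lra V_2$ and an
automorphism $\alpha$ of $\bar E$ such that
\begin{enumerate}
\item $\bar\theta(ev)=\alpha(e)\bar\theta(v)$ for all $e\in\bar E$ and $v\in V_1$;
\item $\chi_1(\{e,e'\})=\chi_2(\{\alpha(e),\alpha(e')\})$ for all commuting
$e,e'\in\bar E$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $B_i=B(W_i,\chi_i)$ and $P_i=P(W_i)$. Let $M$ be a $B_1$-$B_2$-bimodule inducing
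a Morita equivalence. It is finitely generated projective on each side, hence free
over $\OO P_1$ and over $\OO P_2$. Moreover, $B_1$ is the endomorphism algebra of
the right $B_2$-module $M$.

\emph{Step 1.} We show that $P_2$ acts trivially on $M/I(P_1)M$. We have
\[
M/I(P_1)M=\OO E\varepsilon_{\chi_1}\otimes_{B_1}M.
\]
As $p$ does not divide $|E|$, the right module $\OO E\varepsilon_{\chi_1}$ is a
direct sum of lattices $T$ for which $T/\mm T$ is simple. For such a summand,
$T'=T\otimes_{B_1}M$ is a $B_2$-lattice and $T'/\mm T'$ is simple. The normal
$p$-subgroup $P_2$ acts trivially on $T'/\mm T'$, which is therefore a simple
$kE$-module. So the central involution $\iota$ acts on it as $1$ or as $-1$. Since
$p$ is odd, $T'$ is the direct sum of the two eigenspaces of $\iota$, and one of
these is zero by Nakayama's lemma. Thus $\iota$ acts on $T'$ as a scalar. By
\eqref{iota}, $P_2$ acts trivially on $T'$.

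\emph{Step 2.} We construct an isomorphism $\theta:P_1\lra P_2$. View $M$ as a
module over $P_1\times P_2$. Since $M$ is free over $\OO P_1$, multiplication by the
sum of the elements of $P_1$ gives a $P_2$-equivariant isomorphism
$M/I(P_1)M\cong M^{P_1}$. By Step 1 and Theorem \ref{weiss}, $M$ has an $\OO$-basis
$\Sigma$ which is permuted by $P_1\times P_2$.

Both $P_1$ and $P_2$ act freely on $\Sigma$, because $M$ is free over their group
algebras. By Step 1, $P_2$ preserves each $P_1$-orbit. Fix $m_0\in\Sigma$. As
$|P_1|=|P_2|$, we have $P_1m_0=m_0P_2$. So there is a group isomorphism $\theta$
with
\[
xm_0=m_0\theta(x)\qquad(x\in P_1).
\]

\emph{Step 3.} We extend $\theta$ to an isomorphism $B_1\lra B_2$. Let
$r:M\lra\OO P_2$ be the linear map which sends $m_0y$ to $y$ for $y\in P_2$, and
which kills the other elements of $\Sigma$. It satisfies $r(xmy)=\theta(x)r(m)y$
for $x\in P_1$ and $y\in P_2$. Define
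\[
\beta:M\lra B_2,\qquad\beta(m)=\sum_{e\in\bar E}r(m\hat e^{-1})\,\hat e .
\]
A term of this sum does not change if $\hat e$ is replaced by another element of
the coset $P_2A\hat e$. Hence $\beta$ is right $B_2$-linear. Also
$\beta(xm)=\theta(x)\beta(m)$ for $x\in P_1$.

It follows that $\xi=\beta(m_0)$ commutes with $P_2$. The coefficient of $1$ in
$\pi(\xi)$ is $1$, so Lemma \ref{coleman} gives $\pi(\xi)=1$, and $\xi$ is a unit.
Now
\[
m\longmapsto m_0\,\xi^{-1}\beta(m)
\]
is a non-zero idempotent endomorphism of the right $B_2$-module $M$, and it
commutes with the action of $P_1$. It is therefore given by a non-zero idempotent
of $B_1^{P_1}$, so it is the identity. This shows that $\beta$ is injective, and
$\beta$ is surjective because $\xi$ is a unit. The formula
$\beta(bm)=\Theta(b)\beta(m)$ then defines an algebra isomorphism
$\Theta:B_1\lra B_2$ which restricts to $\theta$ on $P_1$.

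\emph{Step 4.} For $e\in\bar E$, the unit $\Theta(\hat e)$ normalizes $P_2$ and
induces $\theta\gamma_e\theta^{-1}$ on it. By Lemma \ref{coleman}, there is a
unique $\alpha(e)\in\bar E$ with
\begin{equation}\label{alpha}
\theta\gamma_e\theta^{-1}\in\Inn(P_2)\gamma_{\alpha(e)},\qquad
\pi\Theta(\hat e)\in k^\times\widehat{\alpha(e)}.
\end{equation}
Let $\bar\theta$ be the similitude induced by $\theta$. The first relation in
\eqref{alpha} gives (1). Since $\bar E$ acts faithfully on $V_1$ and $V_2$, it also
shows that $\alpha$ is an injective homomorphism, hence an automorphism.

For commuting $e$ and $e'$, the commutator of $\hat e$ and $\hat e'$ in $B_1$ is
the scalar $\chi_1(\{e,e'\})$. Applying $\pi\Theta$ and the second relation in
\eqref{alpha}, we find that (2) holds modulo $\mm$. Both sides of (2) are roots of
unity of order prime to $p$, so they are equal.
\end{proof}

\section{The examples}\label{parex}

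In \S\ref{parquat} we construct a family of symplectic $E$-modules which all
become isometric over $\FF_{p^2}$, and which can be told apart over $\FF_p$. The
two theorems of the introduction are special cases, treated in \S\ref{parA} and
\S\ref{parB}.

\subsection{Quaternion planes}\label{parquat}

Choose $x,y\in\ZZ/p^2$ with $x^2+y^2=-1$. The matrices
\[
\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\begin{pmatrix}x&y\\y&-x\end{pmatrix}
\]
generate a quaternion group $Q$ of order $8$ in $\mathrm{SL}_2(\ZZ/p^2)$. It acts
on $U=(\ZZ/p^2)^2$ and preserves the form $\det$. The module $\bar U=U/pU$ is
faithful and absolutely simple.

Let $\nu\in\ZZ/p^2$ reduce to a non-square in $\FF_p^\times$. We define two
symplectic $Q$-modules $W^+$ and $W^-$. Both have underlying module $U\oplus U$,
and the forms are
\[
\det(u_1,u_1')-\det(u_2,u_2')\quad\text{on }W^+,\qquad
\det(u_1,u_1')-\nu\det(u_2,u_2')\quad\text{on }W^-.
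\]

\begin{lemma}\label{planes}
There is a $Q$-equivariant isometry
$\FF_{p^2}\otimes V^-\lra\FF_{p^2}\otimes V^+$. The space $V^+$ has a non-zero
totally isotropic $Q$-submodule, and $V^-$ has none.
\end{lemma}

\begin{proof}
The isometry is $(u_1,u_2)\mapsto(u_1,\sqrt\nu\,u_2)$. The simple submodules of
$\bar U\oplus\bar U$ are the planes $\{(su,s'u)\mid u\in\bar U\}$, for
$(s:s')\in\mathbb{P}^1(\FF_p)$. On such a plane the two forms are
$(s^2-s'^2)\det$ and $(s^2-\nu s'^2)\det$. The first vanishes for $s=s'$, and the
second never vanishes.
\end{proof}

Now let $F$ be a finite group of order prime to $2p$, acting on a non-empty finite
set $\Omega$. Assume that the kernel $A$ of this action is central in $F$. We put
\[
\bar F=F/A,\qquad E=Q^\Omega\rtimes F,\qquad\iota=(-1)_{\omega\in\Omega}\in Q^\Omega .
\]
Both $A$ and $\iota$ are central in $E$. For an $F$-stable subset
$\Delta\subseteq\Omega$, consider the orthogonal sum
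\[
W(\Delta)=\bigoplus_{\omega\in\Omega}W_\omega,\qquad
W_\omega=\begin{cases}W^-&\text{if }\omega\in\Delta,\\
W^+&\text{if }\omega\notin\Delta.\end{cases}
\]
The group $Q^\Omega$ acts componentwise, and $F$ permutes the summands. This makes
$W(\Delta)$ an admissible symplectic $E$-module of rank $4|\Omega|$. We write
$V(\Delta)=\bigoplus_\omega V_\omega$ for its reduction, and we put
$G(\Delta)=G(W(\Delta))$.

\begin{proposition}\label{iso}
For every $\Delta$, there is an isomorphism
$\FF_{p^2}G(\Delta)\cong\FF_{p^2}G(\emptyset)$ which is the identity on $E$.
\end{proposition}

\begin{proof}
Apply the isometry of Lemma \ref{planes} to each summand indexed by $\Delta$. The
resulting map is $E$-equivariant, so Theorem \ref{thmflex} applies.
\end{proof}

Since $Q^\Omega$ is the normal Sylow $2$-subgroup of $\bar E$, every automorphism
$\alpha$ of $\bar E$ preserves it and induces an automorphism $\bar\alpha$ of
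$\bar F$.

\begin{lemma}\label{pattern}
Let $\bar\theta:V(\Delta_1)\lra V(\Delta_2)$ be a similitude, and let $\alpha$ be an
automorphism of $\bar E$ with $\bar\theta(ev)=\alpha(e)\bar\theta(v)$ for all $e$
and $v$. Then there is a permutation $\kappa$ of $\Omega$ such that
\[
\kappa(\Delta_1)=\Delta_2,\qquad
\kappa(h\omega)=\bar\alpha(h)\kappa(\omega)\quad(h\in\bar F,\ \omega\in\Omega).
\]
\end{lemma}

\begin{proof}
The $V_\omega$ are the isotypic components for $Q^\Omega$. As $\alpha$ preserves
$Q^\Omega$, we have $\bar\theta(V_\omega)=V_{\kappa(\omega)}$ for a permutation
$\kappa$. An element of $\bar E$ permutes the components through its image in
$\bar F$, which gives the second identity. By Lemma \ref{planes}, $\omega$ lies in
$\Delta$ if and only if $V_\omega$ has no non-zero totally isotropic
$Q^\Omega$-submodule. This property is preserved by $\bar\theta$, which gives the
first identity.
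\end{proof}

\subsection{Principal blocks}\label{parA}

Take $F=1$ and $\Omega=\{1,\dots,m\}$. For $0\le j\le m$, put
$G_j=G(\{1,\dots,j\})$. This is a solvable group $P\rtimes Q^m$ with
$|P|=p^{8m+1}$. By \S\ref{parblocks}, it has a single $p$-block.

\begin{theorem}\label{thmA}
The algebras $\FF_{p^2}G_j$ are all isomorphic, and so are the Sylow $p$-subgroups
of the $G_j$. For $i\ne j$, the fusion systems of $G_i$ and $G_j$ are not
isomorphic. Moreover, $\OO G_i$ and $\OO G_j$ are not Morita equivalent for any
complete discrete valuation ring $\OO$ of characteristic zero with residue
characteristic $p$.
\end{theorem}

\begin{proof}
The algebras are isomorphic by Proposition \ref{iso}. The Sylow subgroups are
isomorphic because the symplectic modules have the same rank.

An isomorphism of fusion systems is in particular an isomorphism $\theta$ of the
Sylow subgroups which carries the automorphisms induced by $G_i$ onto those induced
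by $G_j$. On Frattini quotients it gives a similitude $\bar\theta$ which conjugates
the image of $E$ onto the image of $E$. Both actions are faithful, so we obtain a
pair $(\bar\theta,\alpha)$ as in Lemma \ref{pattern}. By Theorem \ref{thmrigid}, a
Morita equivalence over $\OO$ gives such a pair as well. In both cases, Lemma
\ref{pattern} yields $i=j$.
\end{proof}

\subsection{Morita-Frobenius numbers}\label{parB}

Assume now that the residue field $k$ of $\OO$ is algebraically closed. Let
$\ell\ne p$ be an odd prime, and choose a prime $q\ne p$ with
$q\equiv1\pmod\ell$. Let $D=\langle a,b\rangle$ be the extraspecial group of order
$\ell^3$ and exponent $\ell$, with centre $A=\langle[a,b]\rangle$. Let $D$ act on the
cyclic group $C_q$ in such a way that $a$ acts with order $\ell$ and $b$ acts
trivially. We put
\[
F=C_q\rtimes D,\qquad\text{so that}\qquad
\bar F=F/A=(C_q\rtimes\langle a\rangle)\times\langle b\rangle .
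\]
For $x\in\FF_\ell$, let $L_x$ be the subgroup of $\bar F$ generated by $ab^x$. It has
order $\ell$ and is not normal, so $\bar F$ acts faithfully on $\bar F/L_x$. Let
$\Omega$ be the disjoint union of two copies of $\bar F/L_x$ for each
$x\in\FF_\ell$. Let $\Delta$ consist of one copy of $\bar F/L_0$ and both copies of
$\bar F/L_1$.

The solvable group $G=G(\Delta)$ has exactly $\ell$ blocks, namely the
$B_\chi=B(W(\Delta),\chi)$ for the characters $\chi$ of $A$. By \S\ref{parblocks},
they have the same defect group and the same fusion system. The principal block is
the one with $\chi=1$.

\begin{theorem}\label{thmB}
The algebras $k\otimes_{\OO}B_\chi$ with $\chi\ne1$ are all isomorphic, whereas the
$\OO$-algebras $B_\chi$ are pairwise not Morita equivalent. For $\chi\ne1$, the
Morita-Frobenius number of $B_\chi$ is $1$ over $k$, and it is the order of $p$ in
$\FF_\ell^\times$ over $\OO$.
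\end{theorem}

\begin{proof}
\emph{Step 1.} We work over $k$. For $s\in\FF_\ell^\times$, there is an automorphism
$\mu_s$ of $F$ which fixes $C_q$ and $a$, and sends $b$ to $b^s$. It acts on $A$ as
the $s$-th power map, and it sends $L_x$ to $L_{sx}$. The rule
$hL_x\mapsto\mu_s(h)L_{sx}$, applied to both copies, is a permutation of $\Omega$
compatible with $\mu_s$. By permuting the factors of $Q^\Omega$ and the summands of
$W(\emptyset)$ accordingly, we extend $\mu_s$ to an automorphism of $G(\emptyset)$.
It sends $\varepsilon_{\chi^s}$ to $\varepsilon_\chi$. Hence the algebras
$kG(\emptyset)\varepsilon_\chi$ with $\chi\ne1$ are isomorphic. The isomorphism of
Proposition \ref{iso} fixes each $\varepsilon_\chi$, so the same holds for the
algebras $kG\varepsilon_\chi$.

\emph{Step 2.} We work over $\OO$. Suppose that $B_{\chi_1}$ and $B_{\chi_2}$ are
Morita equivalent. Let $\alpha$ be given by Theorem \ref{thmrigid}, and let $\kappa$
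be given by Lemma \ref{pattern}. The automorphism $\bar\alpha$ preserves the normal
Sylow subgroup $C_q$ of $\bar F$, so it acts on $\bar F/C_q=D/A$. Since $\Aut(C_q)$
is abelian, this action preserves the homomorphism $D/A\lra\Aut(C_q)$. The kernel
of that homomorphism is $\langle b\rangle$, so the action has the form
\[
a\longmapsto ab^{s'},\qquad b\longmapsto b^{s}
\]
with $s\in\FF_\ell^\times$ and $s'\in\FF_\ell$.

Say that an orbit in $\Omega$ has \emph{type} $x$ if its point stabilizers map onto
$\langle ab^x\rangle$ in $D/A$. The orbits of type $x$ are the two copies of
$\bar F/L_x$, and $\kappa$ sends them to orbits of type $s'+sx$. The set $\Delta$
contains one orbit of type $0$, two of type $1$, and no others. Since
$\kappa(\Delta)=\Delta$, the map $x\mapsto s'+sx$ fixes $0$ and $1$. Hence $s'=0$ and
$s=1$, and $\alpha$ induces the identity on the quotient $D/A$ of $\bar E$.

The projection $E\lra D$ is the identity on $A$. So for commuting $e,e'\in\bar E$,
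the element $\{e,e'\}$ only depends on the images of $e$ and $e'$ in $D/A$. Applying
Theorem \ref{thmrigid}(2) to the commuting elements $a,b\in\bar E$, we obtain
\[
\chi_1([a,b])=\chi_2(\{\alpha(a),\alpha(b)\})=\chi_2([a,b]).
\]
Thus $\chi_1=\chi_2$.

\emph{Step 3.} Raising the coefficients of $\varepsilon_\chi\in kG$ to the power
$p^m$ gives $\varepsilon_{\chi^{p^m}}$. Let $\chi\ne1$. By Step 1, the
Morita-Frobenius number over $k$ is $1$. By Step 2, the number over $\OO$ is the
least $m\geq1$ with $\chi^{p^m}=\chi$, which is the order of $p$ in
$\FF_\ell^\times$.
\end{proof}

The order of $p$ in $\FF_\ell^\times$ exceeds $\log_p\ell$, so it is unbounded as
$\ell$ varies. This proves the last assertion of Theorem \ref{introB}.

\end{document}
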